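\documentclass[11pt]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
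\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sel}{\operatorname{Sel}}
\renewcommand{\phi}{\varphi}

\title[Lifting Galois representations to arbitrary local rings]{Lifting Galois representations of global fields to arbitrary local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a finite field of odd characteristic $p$. Scavia showed that Galois representations of global fields over $k$ need not lift to $W_2(k)$. We prove that they lift to every finite local ring with residue field $k$ which does not surject onto $W_2(k)$. Over $\Q$, this remains true for complete Noetherian local rings, and classifies the rings over which the lifting problem is always solvable. We also obtain finitely ramified lifts with coefficients independent of the representation: $W(k)[\zeta_p]$ over every global field, and $W(k)[\sqrt p]$ over $\Q$. Finally, we show that semisimple representations always lift to $W_2(k)$.
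\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a finite field of characteristic $p$. By a \emph{coefficient ring} we mean a complete Noetherian commutative local ring $R$ with residue field $k$, and we write $\m$ for its maximal ideal. We say that a profinite group $G$ is \emph{$R$-liftable} if, for all $n\geq1$, each continuous homomorphism $G\to\GL_n(k)$ is the reduction of a continuous homomorphism $G\to\GL_n(R)$.

Motivated by Serre's modularity conjecture, Khare \cite{Kha97} lifted two-dimensional Galois representations to $W_2(k)$. The question of Khare and Serre is whether this can be done in every dimension; see also \cite{KL24}. For general fields it cannot, by the work of Merkurjev and Scavia \cite{MS26}. Over local fields there is no obstruction at all: their absolute Galois groups are $W_2(k)$-liftable by B\"ockle \cite{Boc03}, and even $W(k)$-liftable by Luo \cite{Luo26a}.

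The case of a global field $F$ is more delicate. Starting with Ramakrishna \cite{Ram99}, lifts to characteristic zero have been constructed under hypotheses on $p$ and on the residual image; see \cite{KLR05,HR08,FKP21,FKP22}. Two recent theorems concern arbitrary images. Scavia \cite[Theorems~1.2 and~1.3]{Sca26} proved that $G_F$ is $W_2(k)$-liftable when $p=2$, but not when $p$ is odd, $\operatorname{char}(F)\neq p$ and $\mu_{p^2}\not\subset F(\mu_p)$. Luo \cite[Theorem~1.1]{Luo26b} then proved that every representation of $G_F$ over $k$ has a finitely ramified lift to the ring of integers of some $p$-adic field. This field depends on the representation: the proof enlarges $k$ and adjoins $p$-power roots of unity of large order. For odd $p$, these results do not decide whether $G_\Q$ is $R$-liftable for even one coefficient ring $R$ of characteristic zero.

\begin{question}\label{question}
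Let $F$ be a global field. For which coefficient rings $R$ is $G_F$ an $R$-liftable group?
\end{question}

If $\operatorname{char}(F)=p$, then $\operatorname{cd}_p(G_F)\leq1$ and every $R$ will do. \emph{From now on, $p$ is odd and $F$ is a global field of characteristic different from $p$.}

A coefficient ring surjects onto $W_2(k)$ if and only if $p\notin\m^2$, and Scavia's examples apply to all such rings. Our first theorem says that no other finite ring presents an obstruction.

\begin{thm}\label{thm:finite}
Let $R$ be a finite coefficient ring such that $p\in\m^2$. Then $G_F$ is $R$-liftable.
\end{thm}

Since $G_F$ is not finitely generated, one cannot pass to infinite rings by compactness. Nevertheless, we prove the following.

\begin{thm}\label{thm:complete}
Suppose that $\mu_p\not\subset F$, and let $R$ be any coefficient ring such that $p\in\m^2$. Then $G_F$ is $R$-liftable.
\end{thm}

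Together with Scavia's theorem, this settles Question~\ref{question} for $F=\Q$ and every odd prime.

\begin{cor}\label{cor:classification}
Suppose that $\mu_{p^2}\not\subset F(\mu_p)$, and let $R$ be a coefficient ring. If $\mu_p\subset F$, suppose that $R$ is finite. Then $G_F$ is $R$-liftable if and only if $p\in\m^2$.
\end{cor}

The lifts in Theorem~\ref{thm:complete} may be ramified at infinitely many places. Over discrete valuation rings this can be avoided.

\begin{thm}\label{thm:dvr}
Let $\cO$ be the ring of integers of a finite totally ramified extension of $W(k)[1/p]$. Suppose that either
\begin{enumerate}
\item $\cO=W(k)[\zeta_p]$; or
\item $\mu_p\not\subset F$ and $\cO\neq W(k)$.
\end{enumerate}
Then every continuous homomorphism $G_F\to\GL_n(k)$ has a lift to $\GL_n(\cO)$ which is unramified outside a finite set of places.
\end{thm}

For example, every representation of $G_\Q$ over $\F_p$ has a finitely ramified lift to $\Z_p[\sqrt p]$, and by Scavia's theorem this ramification index is optimal. The lifts that we construct have determinant of finite order. If $n\geq2$ and $(n,k)\neq(2,\F_3)$, their image contains the kernel of $\SL_n(\cO)\to\SL_n(k)$.

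We do not treat $p=2$, and we do not know whether the assumption $\mu_p\not\subset F$ can be removed from Theorems~\ref{thm:complete} and~\ref{thm:dvr}(2).

\subsection{Semisimple representations}

The examples of \cite{Sca26} are not semisimple, and Luo \cite[Remark~1.2(3)]{Luo26b} has conjectured that semisimple representations lift to $W(k)$; a proof is announced there as forthcoming work. We do not prove this conjecture, but we establish a version of it at finite level. In particular, the question of Khare and Serre has a positive answer for semisimple representations of global fields.

\begin{thm}\label{thm:semisimple}
Every semisimple continuous representation $G_F\to\GL_n(\overline\F_p)$ lifts to $\GL_n(W_m(\overline\F_p))$ for all $m\geq1$. Every semisimple continuous representation $G_F\to\GL_n(k)$ lifts to $\GL_n(W_2(k))$.
\end{thm}

\subsection{Proof outlines}

Let $\bar\rho\colon G_F\to\GL_n(k)$ be given, and set $\g\coloneqq\mathfrak{sl}_n(k)$. We first lift $\bar\rho$ locally to $W(k)$, with Teichm\"uller determinant; see Proposition~\ref{prop:local}. The proof refines the socle induction of \cite{Luo26a} by means of a monodromy operator. As $p\in\m^2$, these local lifts agree modulo $\m^2$ with the trivial deformation of $\bar\rho$.

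We then lift globally, one power of $\m$ at a time. By Poitou--Tate duality, each obstruction is a functional on classes with coefficients in the Tate dual of $\g$. We allow unipotent ramification at places where $\bar\rho$ is trivial, as in \cite{HR08,FKP21}. We control Frobenius at these places by Lemma~\ref{lem:frobenius}, which combines the idea of \cite[Theorem~9.5.9]{NSW08} with the density argument of \cite{KLR05}. This removes the obstruction, except for its values on certain classes that we call \emph{invisible}. They include the classes inflated from $\Gal(F(\bar\rho,\mu_p)/F)$, which are the source of Scavia's examples. We describe them in Section~\ref{sec:invisible}.

The main difficulty is the passage from $R/\m^2$ to $R/\m^3$. Suppose for simplicity that $p=u^2$, and let $o(\bar\rho)$ be the obstruction to lifting $\bar\rho$ to $W_2(k)$. The obstruction to lifting $(1+ux)\bar\rho$ is then $o(\bar\rho)+x\cup x$. We must therefore solve quadratic equations in the cocycle $x$, and also cubic ones, because $x$ creates new invisible classes. We construct an infinite sequence of cocycles $x_i$ with some control on the products $x_i\cup x_j$ for $i\neq j$, and we use Ramsey's theorem to make all remaining invariants depend only on the order of the indices. A linear combination with coefficients
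\[
(a_1,-a_1,-a_1,a_1,\ \ldots,\ a_r,-a_r,-a_r,a_r),\qquad a_1^2+\dots+a_r^2\equiv p\pmod{\m^3},
\]
then solves all the equations at once; see Proposition~\ref{prop:first}. The idea of starting with many variables and specializing them goes back to Shafarevich \cite[\S9.6]{NSW08}. It is used in \cite{Luo26b} in characteristic $p$, where the equations have no constant term.

Beyond $R/\m^3$ the problem is linear, provided that we allow ourselves to change the previous step, as in the relative deformation theory of Fakhruddin, Khare and Patrikis \cite{FKP21}. If $\mu_p\subset F$, the trace form on $\g$ contributes further invisible classes. We deal with them using places with diagonal inertia, a device also found in \cite{Luo26b}. This requires roots of unity in $R$, which explains the hypotheses of our theorems. The proof of finite ramification in Section~\ref{sec:dvr} follows the strategy of \cite[\S6]{FKP21}, in the form given to it in \cite{Luo26b}.

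For number fields, Demeio's theorem on solvable descent \cite{Dem26} reduces Theorem~\ref{thm:finite} to the vanishing of a Brauer--Manin obstruction. Our proof does not use this reduction.

\subsection*{Notation}

We set $W\coloneqq W(k)$ and $\Tr\coloneqq\Tr_{k/\F_p}$. For a coefficient ring $R$, we write $R_m\coloneqq R/\m^m$ and $\gr^m\coloneqq\m^m/\m^{m+1}$. For an $R$-module $J$, we set $\g(J)\coloneqq\mathfrak{sl}_n(R)\otimes_RJ$.

We let $\chi$ be the $p$-adic cyclotomic character, and we identify the underlying group of $\mu_p$ with $\F_p$. For a finite $p$-primary Galois module $M$, we set $M^D\coloneqq\Hom(M,\mu_{p^\infty})$. Cochains are continuous and normalized.

For a place $v$ of $F$, we let $G_v\subset G_F$ be a decomposition group, which we choose when $v$ is introduced. For a finite place $w\nmid p$, we let $q_w$ be the order of the residue field, $\sigma_w\in G_w$ a lift of arithmetic Frobenius, and $\tau_w$ an element of inertia which generates its maximal pro-$p$ quotient. The letter $T$ denotes a finite nonempty set of places containing the archimedean places and the places above $p$, and $G_T$ is the largest quotient of $G_F$ unramified outside $T$.

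\section{Preliminaries on the lifting problem}\label{sec:prelim}

\subsection{The obstruction with local conditions}

Let $M$ be a finite $p$-primary $G_T$-module. A \emph{relative cocycle} is a cocycle $c\in Z^2(G_T,M)$ together with cochains $c_v\in C^1(G_v,M)$, for $v\in T$, such that $dc_v=c|_{G_v}$. A cochain $b\in C^1(G_F,M)$ \emph{trivializes} $c$ if $db=c$ and $c_v-b|_{G_v}$ is a coboundary for every $v\in T$. We let $H^2_c(G_T,M)$ be the group of relative cocycles, modulo those which are trivialized by a cochain on $G_T$. Sending $(y_v)$ to $(0,(y_v))$ defines a map
\[
\partial\colon\bigoplus_{v\in T}H^1(G_v,M)\longrightarrow H^2_c(G_T,M).
\]
Poitou--Tate duality \cite[Chapter~I, \S4]{Mil06}, \cite[\S5.4]{Nek06} gives a perfect pairing between the finite groups $H^2_c(G_T,M)$ and $H^1(G_T,M^D)$, functorial in $M$:
\begin{equation}\label{eq:pairing}
\langle c,\xi\rangle=\sum_{v\in T}\inv_v(c_v\cup\xi-\epsilon),\qquad \epsilon\in C^2(G_T,\mu_{p^\infty}),\quad d\epsilon=c\cup\xi.
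\end{equation}

\begin{rmk}\label{rmk:enlarge}
Let $w\notin T$. We may extend $c$ to a relative cocycle for $T\cup\{w\}$ by choosing $c_w$, and an unramified choice exists. If $c_w$ is unramified, or if the cocycle $\xi\in Z^1(G_T,M^D)$ vanishes on $G_w$, then the new term in \eqref{eq:pairing} is the invariant of an unramified cocycle. Hence $\langle c,\xi\rangle$ does not change.
\end{rmk}

Fix $\bar\rho\colon G_F\to\GL_n(k)$, and let $\delta$ be the Teichm\"uller lift of $\det\bar\rho$. \emph{In Sections~\ref{sec:invisible}--\ref{sec:dvr}, all lifts of $\bar\rho$ and of its local restrictions have determinant $\delta$.}

Let $I'\subset I$ be proper open ideals of a coefficient ring $R$ with $I^2\subset I'$. Let $\rho\colon G_T\to\GL_n(R/I)$ be a lift of $\bar\rho$ and, for $v\in T$, let $\rho_v$ be a lift of $\rho|_{G_v}$ to $R/I'$, all of determinant $\delta$. Choose a set-theoretic lift $\widetilde\rho$ of $\rho$ to $R/I'$, of determinant $\delta$, and write
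\[
\widetilde\rho(\sigma)\widetilde\rho(\sigma')=(1+c(\sigma,\sigma'))\widetilde\rho(\sigma\sigma'),\qquad \widetilde\rho|_{G_v}=(1+c_v)\rho_v.
\]
We call the class of $c$ in $H^2_c(G_T,\g(I/I'))$ the \emph{obstruction} of $(\rho,(\rho_v))$. It is functorial in $(R,I,I')$. If $db=c$, then $(1-b)\widetilde\rho$ is a homomorphism, and its restriction to $G_v$ is $(1+c_v-b)\rho_v$. If $b$ trivializes $c$, this restriction is a conjugate of $\rho_v$.

\subsection{Prescribing inertia}

\begin{lemma}\label{lem:inertia}
Let $M$ be a finite $\F_p[G_T]$-module and let $L/F$ be a finite Galois extension. Let $\mathcal A$ be a set of pairs $(\sigma,e)$ with $\sigma\in G_{F(\mu_p)}$ and $e\in M^\sigma$, stable under scaling $e$ by $\F_p$. Suppose that a relative cocycle $c$ is orthogonal to
\[
\{\xi\in H^1(G_T,M^D):\xi(\sigma)(e)=0\text{ for all }(\sigma,e)\in\mathcal A\}.
\]
Then $c$ is trivialized by a cochain $b$ on $G_{T\cup Q}$, where $Q$ is a finite set of places outside $T$ and unramified in $L$, such that for every $w\in Q$ there is $(\sigma,e)\in\mathcal A$ with $\sigma_w|_L=\sigma|_L$ and $b(\tau_w)=e$.
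\end{lemma}

\begin{proof}
The functional $\langle c,-\rangle$ is a finite sum of functionals $\xi\mapsto\xi(\sigma)(e)$ with $(\sigma,e)\in\mathcal A$. Enlarge $L$ so that $M$, $\mu_p$ and all elements of $Z^1(G_T,M^D)$ are inflated from $\Gal(L/F)$. For each summand, choose by Chebotarev's theorem a new place $w$ with $\sigma_w|_L=\sigma|_L$, and let $Q$ be the set of these places. There are cocycles $y_w\in Z^1(G_w,\F_pe)$ such that
\[
\langle c,\xi\rangle+\sum_{w\in Q}\inv_w(y_w\cup\xi)=0\qquad\text{for all }\xi\in H^1(G_T,M^D).
\]
Extend $c$ to $T\cup Q$ by letting $c_w$ be the sum of $y_w$ and an unramified cochain. By Remark~\ref{rmk:enlarge}, the result is orthogonal to all classes unramified at $Q$. By global and local duality, it is the image under $\partial$ of a family of unramified classes at $Q$. After subtracting these from the $c_w$, it is trivialized by a cochain $b$ on $G_{T\cup Q}$, and $b(\tau_w)=y_w(\tau_w)$.
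\end{proof}

\subsection{Prescribing Frobenius}

Let $K\subset L$ be finite Galois extensions of $F$ with $\mu_p\subset K$, and let $L_0/K$ be the largest elementary abelian $p$-extension contained in $L$. Let $M$ be a finite $\F_p[\Gal(K/F)]$-module. By a \emph{generating family} we mean a family $(s_i,e_i)_{i\in I}$ made of three copies of a finite subset of $\Gal(L/L_0)\times M$ whose second components span $M$.

\begin{lemma}\label{lem:frobenius}
Suppose that $L_0/F$ is unramified outside $T$, and let $(s_i,e_i)_{i\in I}$ be a generating family. Let $Q$ be a finite set of places disjoint from $T$, and let $x\in H^1(G_{T\cup Q},M)$ be locally trivial at $T$. For $w\in Q$, let $y_w\in H^1(G_w,M)$ be such that $y_w-x_w$ is unramified. Suppose that each $y_w$ is either unramified or of the form $\psi\otimes e$, with $\psi\in H^1(G_w,\F_p)$ and $e\in M^{G_w}$.

Then there exist distinct places $w_i\notin T\cup Q$, split in $K$ and unramified in $L$, and characters $\psi_i\in H^1(K,\F_p)$, with the following properties for suitable choices of $G_{w_i}$, $\sigma_{w_i}$ and $\tau_{w_i}$.
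\begin{enumerate}
\item The character $\psi_i$ is locally trivial above $T$ and is ramified at a single prime of $K$. Moreover, $\psi_i(\tau_{w_i})=1$ and $\sigma_{w_i}|_L=s_i$.
\item The class $x'\coloneqq x+\sum_i\Cor_{K/F}(\psi_i\otimes e_i)$ satisfies $x'_w=y_w$ for all $w\in Q$, and $x'(\sigma_{w_i})=0$ for all $i$.
\end{enumerate}
\end{lemma}

Observe that $x'$ is then locally trivial at $T$ and that $x'(\tau_{w_i})=e_i$.

\begin{proof}
Set $\Delta\coloneqq\Gal(K/F)$, and let $\omega\colon\Delta\to\F_p^\times$ be the mod $p$ cyclotomic character.

\emph{Step 1: candidate primes.} Corestriction from the primes above $w\in Q$ is surjective on unramified classes, and the $e_i$ span $M$. Hence we may write $(y_w-x_w)_{w\in Q}=\sum_i\Cor(\eta_i\otimes e_i)$, where $\eta_i$ is a family of unramified characters at the primes of $K$ above $Q$. These are the Kummer characters of a family $u_i$ of local units, which we view as an id\`ele.

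Let $K'/K$ be the largest elementary abelian $p$-extension unramified outside $T\cup Q$. We have $K'\cap L=L_0$, and both $s_i$ and the Artin symbol of $u_i$ are trivial on $L_0$. Thus there is a set $\mathcal P_i$ of primes $\fp$ of $K$, of positive Dirichlet density, which are split over $F$, have Frobenius conjugate to $s_i$ in $L$, and have Frobenius in $K'$ inverse to the Artin symbol of $u_i$. By class field theory, for every $\fp\in\mathcal P_i$ there is $\varpi_\fp\in K^\times$ such that:
\begin{itemize}
\item modulo $p$th powers, $\varpi_\fp$ is trivial above $T$ and equal to $u_i$ above $Q$;
\item modulo $p$, the valuation of $\varpi_\fp$ is $1$ at $\fp$ and $0$ elsewhere.
\end{itemize}
Let $\psi_\fp$ be the Kummer character of $\varpi_\fp$. At $\fp$, choose a Frobenius element $\sigma_\fp$ which restricts to $s_i$ and satisfies $\psi_\fp(\sigma_\fp)=0$, and choose $\tau_\fp$ with $\psi_\fp(\tau_\fp)=1$. After replacing $\mathcal P_i$ by a subset of positive upper density, we may assume that
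\[
d_i\coloneqq x(\sigma_\fp)+\Cor(\psi_\fp\otimes e_i)(\sigma_\fp)\in M
\]
is independent of $\fp\in\mathcal P_i$.

Take any primes $\fp_i\in\mathcal P_i$ above distinct places $w_i$. All the required properties hold, except possibly the vanishing of
\begin{equation}\label{eq:linking}
x'(\sigma_{w_i})=d_i+\sum_{j\neq i}\sum_{g\in\Delta}\ell_{ij}(g)\,ge_j,\qquad \ell_{ij}(g)\coloneqq\psi_{\fp_j}(\mathrm{Frob}_{g^{-1}\fp_i}).
\end{equation}
Hilbert reciprocity for $\varpi_{\fp_i}$ and $g\varpi_{\fp_j}$ gives
\begin{equation}\label{eq:hermitian}
\ell_{ji}(g^{-1})=\omega(g)\ell_{ij}(g).
\end{equation}

\emph{Step 2: every system $(\ell_{ij})_{i\neq j}$ satisfying \eqref{eq:hermitian} occurs.} The function $\ell_{ji}$ records the Frobenius of $\fp_j$ in the extension of $K$ generated by the $p$th roots of the conjugates of $\varpi_{\fp_i}$. This extension has degree $p^{|\Delta|}$, and the extensions attached to primes above distinct places of $F$ are linearly disjoint, as one sees from their ramification.

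Let $\mathcal P$ be a set of primes of positive upper density, and fix a value for $\ell_{ji}$. Call $\fp\in\mathcal P_i$ bad if the primes of $\mathcal P$ which give this value have density zero. If there are $N$ bad primes above distinct places, then $\mathcal P$ has upper density at most $(1-p^{-|\Delta|})^N$. Hence only finitely many primes are bad. We may therefore choose the $\fp_i$ one at a time, replacing at each stage the remaining sets $\mathcal P_j$ by subsets of positive upper density on which $\ell_{ji}$ has the prescribed value.

\emph{Step 3: some such system makes \eqref{eq:linking} vanish for all $i$.} By linear algebra, it suffices to prove that $\sum_i\phi_i(d_i)=0$ whenever the functionals $\phi_i\in\Hom(M,\F_p)$ satisfy
\begin{equation}\label{eq:cokernel}
\phi_i(ge_j)+\omega(g)\phi_j(g^{-1}e_i)=0\qquad(i\neq j,\ g\in\Delta).
\end{equation}
Consider a linear relation among the $e_i$ which involves only two of the three copies. Applying \eqref{eq:cokernel} with $g=1$ and $j$ in the third copy, we see that the $\phi_i$ satisfy the same relation. Thus $\phi_i=B(e_i,-)$ for a bilinear form $B$ on $M$. By \eqref{eq:cokernel}, $B$ is an alternating equivariant pairing $M\times M\to\mu_p$.

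Now choose the $\fp_i$ arbitrarily, and consider $B_*(x'\cup x')\in H^2(F,\mu_p)$. By the assumptions on $x$ and on the $y_w$, it is locally trivial away from the $w_i$. Its invariant at $w_i$ is $B(e_i,x'(\sigma_{w_i}))$ times a nonzero constant independent of $i$. Brauer reciprocity gives $\sum_i\phi_i(x'(\sigma_{w_i}))=0$. By \eqref{eq:linking}--\eqref{eq:cokernel}, this sum equals $\sum_i\phi_i(d_i)$.
\end{proof}

\section{Local lifts with Teichm\"uller determinant}\label{sec:local}

\begin{prop}\label{prop:local}
Let $v$ be a place of $F$. Every finite-dimensional representation $V$ of $G_v$ over $k$ lifts to a $W$-lattice $\widetilde V$ whose determinant is the Teichm\"uller lift of $\det V$. If $v$ is finite, we may also require that $\Hom_{G_v}(\widetilde V,\widetilde V(1))=0$.
\end{prop}

Since $p$ is odd, the archimedean case is clear. In the rest of this section $v$ is finite and $G\coloneqq G_v$. Let $\psi\colon G\to1+p\Z_p$ be the pro-$p$ part of $\chi$, and let $G_\infty$ be its kernel. Then $\operatorname{cd}_p(G_\infty)\leq1$, and $G=G_\infty\rtimes\gamma^{\Z_p}$ for some $\gamma\in G$.

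\subsection{A monodromy map}

For a finite $p$-primary $G$-module $M$, let $M^\natural\coloneqq M(-1)_{G_\infty}$ be the module of coinvariants.

\begin{lemma}\label{lem:monodromy}
There is a natural surjection $\nu\colon H^1(G,M)\to(M^\natural)^G$ with the following property. Let $0\to M'\to M\to M''\to0$ be an exact sequence which remains exact after applying $\natural$. If $e''\in H^1(G,M'')$ and $\mu\in(M^\natural)^G$ lifts $\nu(e'')$, then $e''$ lifts to a class $e\in H^1(G,M)$ such that $\nu(e)=\mu$.
\end{lemma}

\begin{proof}
Set $X\coloneqq H^1(G_\infty,M)$, and let $G_j\supset G_\infty$ be the subgroup of index $p^j$ in $G$. The Hochschild--Serre spectral sequence and local duality give isomorphisms
\[
X/(\gamma^{p^j}-1)X\simeq H^2(G_j,M)\simeq M(-1)_{G_j},
\]
under which corestriction corresponds to the projections. We obtain an equivariant surjection $X\to M^\natural$ which is bijective on $G$-coinvariants. Its kernel $X_0$ equals $(\gamma^{p^j}-1)X$ for all large $j$. Hence $X_0=(p,\gamma-1)X_0$, and so $X_0=(\gamma-1)X_0$. It follows that the composite $\nu\colon H^1(G,M)\to X^G\to(M^\natural)^G$ is surjective.

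The complex $[M\to Z^1(G_\infty,M)]$ computes the cohomology of $G_\infty$, is exact in $M$, and maps naturally to $M^\natural[-1]$. Taking cones of $\gamma-1$, we get a commutative diagram with exact rows
\[
\begin{tikzcd}[column sep=small]
H^1(G,M')\arrow[r]\arrow[d,two heads]&H^1(G,M)\arrow[r]\arrow[d]&H^1(G,M'')\arrow[r]\arrow[d]&H^2(G,M')\arrow[d,"\wr"]\\
(M'^\natural)^G\arrow[r]&(M^\natural)^G\arrow[r]&(M''^\natural)^G\arrow[r]&(M'^\natural)_G,
\end{tikzcd}
\]
and a diagram chase concludes the proof.
\end{proof}

\subsection{Split lattices}

Let $U$ be a simple module over $k$ for a finite solvable group. It lifts to a $W$-lattice $\widetilde U$ for the same group such that $\End(\widetilde U)\to\End(U)$ is surjective on equivariant endomorphisms; see \cite[Proposition~2.1]{Luo26a}. As $p$ is odd, Isaacs \cite{Isa74} shows that an irreducible Brauer character of a solvable group has a unique $p$-rational lift, and that the constituents of its restriction to a normal subgroup are again such lifts. In particular, $\widetilde U$ is unique up to isomorphism. This applies to $G$ and $G_\infty$, which are prosolvable.

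We call a $W[G]$-lattice \emph{split} if its restriction to $G_\infty$ is a direct sum of lattices $\widetilde U$, for simple $k[G_\infty]$-modules $U$. Twists of split lattices by $\chi$ and by powers of $\psi$ are split. If $P$ is a simple $k[G]$-module, then $\widetilde P$ is split. Indeed, the required decomposition exists after inverting $p$, by Isaacs' theorem. It then exists integrally because, by Nakayama's lemma, $W[G_\infty]$ acts through a product of matrix algebras over unramified extensions of $W$.

Let $X$ and $Y$ be split lattices. The formation of $\Hom_{G_\infty}(Y,X)$ commutes with reduction modulo $p^j$, and
\[
(f,f')\longmapsto\sum_U\tr_W\bigl(ff'\mid\Hom_{G_\infty}(\widetilde U,X)\bigr)
\]
is a perfect $G$-invariant pairing between $\Hom_{G_\infty}(Y,X)$ and $\Hom_{G_\infty}(X,Y)$. As coinvariants are dual to invariants, we obtain equivariant isomorphisms
\begin{equation}\label{eq:natural}
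\Hom(Y,X/p^j)^\natural\simeq\Hom_{G_\infty}(Y(1),X)/p^j,
\end{equation}
functorial in $X$ and $Y$ and compatible with change of $j$. For $j=1$, the construction only involves the reductions, and applies to all $k[G]$-modules which are semisimple over $G_\infty$.

\subsection{Proof of Proposition~\ref{prop:local}}

Let $0=V_0\subset V_1\subset\cdots$ be the socle filtration of $V|_{G_\infty}$. It is $G$-stable. Set $S_i\coloneqq V_i/V_{i-1}$ and $S\coloneqq\bigoplus_iS_i$. By \eqref{eq:natural}, applying $\nu$ to the extensions $V_{i+1}/V_{i-1}$ gives an equivariant map $N\colon S(1)\to S$ of degree $-1$.

\emph{Step 1: lifting $(S,N)$.} For a module $P$ and integers $a\leq b$, the \emph{string} $P[a,b]$ is the graded module with $P(b-i)$ in degree $i$ for $a\leq i\leq b$, on which $N$ acts by the identity maps. For homomorphisms which commute with $G_\infty$, $N$ and the grading, we have
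\begin{equation}\label{eq:strings}
\Hom(P[a,b],P'[a',b'])=\begin{cases}\Hom_{G_\infty}(P,P'(b'-b)),&a\leq a'\leq b\leq b',\\0,&\text{otherwise.}\end{cases}
\end{equation}
Over $G_\infty$, the pair $(S,N)$ is a direct sum of strings. Choose a total order on the intervals $[a,b]$ for which $a+b$ is nondecreasing. By \eqref{eq:strings}, the sum of the strings whose interval is at least a given one does not depend on the decomposition, and so it is $G$-stable. Refining this filtration, we obtain a $G$-stable filtration of $(S,N)$ which splits over $G_\infty$, and whose graded pieces are strings $P[a,b]$ with $P$ a simple $k[G]$-module. Thus $S$ is obtained from the direct sum of these strings by composing the action of $\gamma$ with a block unitriangular automorphism $u$, which commutes with $G_\infty$, $N$ and the grading.

Lift each $P[a,b]$ to the \emph{centered} string $(\widetilde P\otimes\psi^{-(b-a)/2})[a,b]$. By \eqref{eq:strings}, $u$ lifts to a block unitriangular automorphism $\widetilde u$ of their direct sum. Compose the action of $\gamma$ with $\widetilde u$. The resulting operator has $p$-power order modulo $p$, so we obtain a continuous action of $G$. This gives a split lift $(\widetilde S,\widetilde N)$ of $(S,N)$ which is an iterated extension of centered strings. Its determinant has finite order, and so it is a Teichm\"uller lift.

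\emph{Step 2: lifting $V$.} By descending induction, we construct lifts $X_i$ of $V/V_{i-1}$ as extensions of $X_{i+1}$ by $\widetilde S_i$. Suppose that $X_{i+1}$ has been constructed. For every split lattice $Y$ and every $j\geq1$, we have
\begin{equation}\label{eq:socle}
\Hom_{G_\infty}(Y,X_{i+1}/p^j)=\Hom_{G_\infty}(Y,\widetilde S_{i+1}/p^j).
\end{equation}
Indeed, for $j=1$ this is the definition of the socle. In general, the left side contains the right side, and by d\'evissage its length is no larger.

Set $M_j\coloneqq\Hom(X_{i+1},\widetilde S_i/p^j)$. Dualizing \eqref{eq:socle} and using \eqref{eq:natural}, we find that
\[
M_j^\natural=\Hom_{G_\infty}(\widetilde S_{i+1}(1),\widetilde S_i)/p^j.
\]
Hence Lemma~\ref{lem:monodromy} applies to the sequences $0\to M_1\to M_{j+1}\to M_j\to0$. It shows that the class of $V/V_{i-1}$ lifts to a compatible system of classes $e_j\in H^1(G,M_j)$ with $\nu(e_j)=\widetilde N$. This system defines $X_i$. The lattice $\widetilde V\coloneqq X_1$ lifts $V$, and $\det\widetilde V=\det\widetilde S$.

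\emph{Step 3: maps to the Tate twist.} Suppose that $f\colon\widetilde V\to\widetilde V(1)$ is equivariant and nonzero. By \eqref{eq:socle}, it preserves the filtrations. Its leading term is a nonzero homogeneous map $\widetilde S\to\widetilde S(1)$, which commutes with $\widetilde N$ by the naturality of $\nu$. By d\'evissage, there are centered strings $\Sigma,\Sigma'$ and a nonzero map $\Sigma\to\Sigma'(1)$ commuting with $G$ and $\widetilde N$. Consider the exponents of $\psi$ which occur in its image. Their average is at most $0$, because the image is a quotient of $\Sigma$. It is at least $1$, because the image is a subobject of $\Sigma'(1)$. This contradiction completes the proof.\qed

\section{Invisible classes}\label{sec:invisible}

The reduction map $\GL_n(W)\to\GL_n(k)$ splits if $n=1$ or $(n,k)=(2,\F_3)$, and then Theorems~\ref{thm:finite}, \ref{thm:complete} and~\ref{thm:dvr} are clear. We exclude these cases until the end of Section~\ref{sec:dvr}.

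\subsection{A lemma on commuting matrices}

\begin{lemma}\label{lem:lie}
Let $B\colon\g\times\g\to\F_p$ be a biadditive map such that $B(A,E)=0$ whenever $E$ has rank one and commutes with $A$. Then there exist unique $a\in\mathfrak{pgl}_n(k)$ and $\lambda\in k$ such that
\[
B(A,X)=\Tr\bigl(\tr(a[A,X])+\lambda\tr(AX)\bigr).
\]
\end{lemma}

\begin{proof}
Write $B(A,X)=\Tr\tr(Af(X))$, where $f\colon\g\to\mathfrak{pgl}_n(k)$ is additive. The hypothesis means that $f(E)\in[\mathfrak{pgl}_n(k),E]$ for every $E\in\g$ of rank one. We must show that $f=\ad(a)+\lambda$ for unique $a$ and $\lambda$. Uniqueness follows by evaluating at the matrix units $e_{ij}$. For existence, apply the hypothesis to all multiples of $E$. This shows that each semilinear component of $f$ satisfies it, so we may assume that $f(cX)=c^\theta f(X)$ for some $\theta\in\operatorname{Aut}(k)$.

For $i\neq j$ and $t\in k$, set $h_{ij}\coloneqq e_{ii}-e_{jj}$, $v_t\coloneqq e_i+te_j$, $\phi_t\coloneqq te_i^*-e_j^*$ and
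\[
E_t\coloneqq v_t\otimes\phi_t=th_{ij}-e_{ij}+t^2e_{ji}.
\]

Suppose that $n=2$, so that $\mathfrak{pgl}_2(k)=\g$ and $|k|\geq5$. We have $\tr(E_tf(E_t))=0$ for all $t$. If $\theta\neq1$, the nine functions $t^\alpha(t^\theta)^\beta$, for $0\leq\alpha,\beta\leq2$, are distinct monomials of degree less than $|k|$, and so $f=0$. If $\theta=1$, the quadratic form $\tr(Xf(X))$ vanishes at five points of the conic $\tr(X^2)=0$, and so it is a multiple of $\tr(X^2)$. As every alternating form on $\g$ is of the form $\tr(a[X,Y])$, we are done.

Suppose that $n\geq3$. For $E=v\otimes\phi$, the hypothesis says that $f(E)$ has a representative of trace zero which maps $\ker\phi$ into $kv$. In particular, every representative preserves $kv$ and $\ker\phi$, and is scalar on $\ker\phi/kv$. Thus
\[
f(e_{ij})=\lambda_{ij}e_{ij}+\sum_{r\neq i}\alpha_r^{ij}e_{rj}-\sum_{r\neq j}\beta_r^{ij}e_{ir},\qquad\alpha_j^{ij}=\beta_i^{ij}.
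\]
Let $i,j,l$ be distinct, take $E=ce_{ij}+e_{il}$, and apply $f(E)$ to $e_j-ce_l$. With $\gamma_r(c)\coloneqq c^\theta\alpha_r^{ij}-c\alpha_r^{il}$, we obtain $\gamma_r(c)=0$ for $r\neq i,j,l$, and $c\gamma_j(c)+\gamma_l(c)=0$. Replacing $c$ by $-c$ shows that all the $\gamma_r$ vanish. Hence $\alpha_r^{ij}$ is independent of $j$, and is zero if $\theta\neq1$. By transposition, $\beta_r^{ij}$ is independent of $i$, and is zero if $\theta\neq1$. After subtracting $\ad(a)$, where $a_{ri}=\alpha_r^{ij}$ and $a_{ii}=0$, we may assume that $f(e_{ij})=\lambda_{ij}e_{ij}$.

The hypothesis for $E_1$ and $E_{-1}$ now shows that $f(h_{ij})$ is represented by a traceless matrix supported in the rows and columns $i,j$. So is $f(E_t)$, and we may write $f(E_t)v_t=-\kappa_tv_t$ and $\phi_tf(E_t)=\kappa_t\phi_t$. The hypothesis for $v_t\otimes(\phi_t+ce_l^*)$ and for $(v_t+ce_l)\otimes\phi_t$ gives
\[
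c\kappa_t=c^\theta(t\lambda_{il}-t^\theta\lambda_{jl})=c^\theta(t\lambda_{lj}-t^\theta\lambda_{li})\qquad(c,t\in k).
\]
If $\theta\neq1$, all the $\kappa_t$ and $\lambda_{ij}$ vanish. Then $f(h_{ij})$ kills $v_1$ and $v_{-1}$, and $f=0$.

If $\theta=1$, then $\kappa_t=td_{ij}$, where
\begin{equation}\label{eq:dij}
d_{ij}=\lambda_{il}-\lambda_{jl}=\lambda_{lj}-\lambda_{li}.
\end{equation}
The equations $f(E_t)v_t=-\kappa_tv_t$, for $t=\pm1$, give
\[
f(h_{ij})=(\lambda_{ij}-d_{ij})e_{ii}-(\lambda_{ji}+d_{ij})e_{jj},
\]
and so $2d_{ij}=\lambda_{ij}-\lambda_{ji}$. By \eqref{eq:dij}, the element $\lambda\coloneqq(\lambda_{ij}+\lambda_{ji})/2$ is independent of $i$ and $j$. Therefore $f(h_{ij})=\lambda h_{ij}$, $\lambda_{ij}=\lambda+d_{ij}$ and $d_{il}=d_{ij}+d_{jl}$. This means that $f-\lambda=\ad(a)$ for a diagonal matrix $a$.
\end{proof}

\subsection{Steinberg lifts}\label{subsec:steinberg}

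Let $K$ be the extension of $F$ cut out by $\bar\rho$ and $\mu_p$, and set $C\coloneqq\chi(G_K)\subset1+p\Z_p$. Let $R$ be a coefficient ring, and let $N_i$ be the kernel of $\SL_n(R)\to\SL_n(R_i)$. Since $\g$ is perfect, $N_{2i}$ is the closed commutator subgroup of $N_i$.

A \emph{root element} is a $\GL_n(R)$-conjugate $E$ of $e_{12}$. Root elements span $\mathfrak{sl}_n(R)$. For $s=(g,z)\in N_1\times C$, we call the pair $(s,E)$ \emph{admissible} if $gEg^{-1}=zE$. For example, if we set
\[
h(x)\coloneqq\diag(x,x^{-1},1,\dots,1),
\]
then $((h(z^{1/2}),z),e_{12})$ is admissible. As $p$ is odd, the centralizer of $E$ in $\SL_n$ is smooth. Therefore a solution $g$ of $gEg^{-1}=zE$ modulo a proper ideal lifts to a solution over $R$.

Let $w\nmid p$ be a finite place which splits in $K$. A \emph{Steinberg lift} at $w$ is a homomorphism $\rho_w\colon G_w\to N_1$ such that, for some root element $E$ and some $t\in\m$,
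\[
\rho_w(\tau_w)=1+tE,\qquad\rho_w(\sigma_w)E\rho_w(\sigma_w)^{-1}=q_wE.
\]
Any two such matrices define a Steinberg lift. We allow $t=0$.

\emph{In the rest of this section, we assume that $p\in\m^2$.} Let $\cG$ be the group of pairs $(g,z)\in\GL_n(R)\times\Z_p^\times$ such that $\det g$ is a Teichm\"uller element and $(g\bmod\m,z)$ lies in the image of $(\bar\rho,\chi)$. It is an extension of $\Gal(K/F)$ by $N_1\times C$. For $m\geq2$, a lift $\rho$ of $\bar\rho$ to $R_m$ defines a homomorphism
\[
\widehat\rho\coloneqq(\rho,\chi)\colon G_F\longrightarrow\cG/N_m.
\]
We call $\rho$ \emph{full} if $\widehat\rho$ is surjective. By the Frattini argument, this only depends on $\rho$ modulo $\m^2$.

The group $\Phi\coloneqq N_4\times C^p$ is contained in the Frattini subgroup of $N_2\times C$. We fix a subset $U\subset N_1$ with the following property:
\begin{equation}\label{eq:U}
\parbox{0.8\textwidth}{for every admissible pair $(s,E)$, there is an admissible pair $(s',E)$ with $s'\in s\Phi\cap(U\times C)$.}
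\end{equation}
The reader may take $U=N_1$ until Section~\ref{sec:dvr}. We say that a finite place $w\nmid p$ is \emph{adapted} to $(\rho,E)$ if it splits in $K$, the lift $\rho$ is unramified at $w$, the matrix $\rho(\sigma_w)$ is the reduction of an element of $U$, and $\rho(\sigma_w)E\rho(\sigma_w)^{-1}=q_wE$ over $R_m$.

\subsection{The structure of invisible classes}

Let $J$ be a finite $R$-module with $\m^2J=0$. Then $pJ=0$. The group $\cG$ acts on $\g(J)$ and $\g(J)^D$, and $N_2\times C$ acts trivially. We call $\xi\in H^1(\cG,\g(J)^D)$ \emph{invisible} if
\[
\xi(s)(E\otimes t)=0\qquad\text{for all admissible pairs $(s,E)$ and all $t\in J$.}
\]
This does not depend on the choice of cocycle, because $s$ fixes $E\otimes t$. If a full lift $\rho\colon G_T\to\GL_n(R_m)$ is given, a class in $H^1(G_T,\g(J)^D)$ is called invisible if it is the pullback along $\widehat\rho$ of a class on $\cG/N_m$ which is invisible on $\cG$.

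\begin{lemma}\label{lem:invisible}
Suppose that $\m J=0$, and let $\xi\in H^1(\cG,\g(J)^D)$ be invisible. Then $\xi$ vanishes on $N_2\times C$, and there are unique $k$-bilinear maps
\[
a_\xi\colon\gr^1\times J\longrightarrow\mathfrak{pgl}_n(k),\qquad\lambda_\xi\colon\gr^1\times J\longrightarrow k
\]
such that, for all $u\in\gr^1$, $t\in J$ and $A,X\in\g$,
\begin{equation}\label{eq:invariants}
\xi(1+uA)(X\otimes t)=\Tr\bigl(\tr(a_\xi(u,t)[A,X])+\lambda_\xi(u,t)\tr(AX)\bigr).
\end{equation}
If we identify $\mathfrak{pgl}_n(k)$ with $\g^D$ using $\Tr\circ\tr$, the values of $a_\xi$ are $\cG$-invariant. If $\mu_p\not\subset F$, then $\lambda_\xi=0$.
\end{lemma}

\begin{proof}
The restriction of $\xi$ to $N_1\times C$ is a $\cG$-equivariant homomorphism, so it kills $N_2$. Since $h(z^{1/2})\in N_2$, for every $z\in C$ and every $E$ there is an admissible pair $((g,z),E)$ with $g\in N_2$. Hence $\xi$ kills $C$. If $A$ commutes with the reduction of $E$, then $1+uA\in N_1/N_2$ lifts to an element of $N_1$ commuting with $E$. Thus Lemma~\ref{lem:lie} gives \eqref{eq:invariants}. By the uniqueness in that lemma, $a_\xi$ and $\lambda_\xi$ are $k$-bilinear, and their values are invariant in $\g^D$ and $k(1)$, respectively.
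\end{proof}

\begin{lemma}\label{lem:two-step}
Suppose that $\m^2J=0$. Let $\widetilde\xi\in H^1(\cG,\g(J)^D)$ be invisible, and let $\xi$ be its image in $H^1(\cG,\g(\m J)^D)$, which is also invisible.
\begin{enumerate}
\item We have $a_\xi(u,u't)=a_\xi(u',ut)$ for all $u,u'\in\m$ and $t\in J$.
\item If $a_\xi=0$ and $\lambda_\xi=0$, then $\xi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $E$ be a root element. The elements $g=1+uE$ and $g'=1+u'E$ commute, so that $(g-1)\widetilde\xi(g')=(g'-1)\widetilde\xi(g)$. Evaluate this at $X\otimes t$ and use \eqref{eq:invariants}. Since $\tr(E[E,X])=0$, we find that $a_\xi(u',ut)-a_\xi(u,u't)$ is orthogonal to $[E,[E,X]]=-2\tr(EX)E$. These elements span $\g$.

(2) The cocycle $\xi$ vanishes on $N_1$. Hence $\widetilde\xi|_{N_1}$ is a homomorphism to $\g(J/\m J)^D$. As in Lemma~\ref{lem:invisible}, it is given by formula \eqref{eq:invariants} for some bilinear maps $a'$ and $\lambda'$ on $\gr^1\times(J/\m J)$. For $g\in\cG$ and $g'\in N_1$, the cocycle relation gives
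\[
g\widetilde\xi(g^{-1}g'g)-\widetilde\xi(g')=(g'-1)\widetilde\xi(g).
\]
Take $g'\equiv1+uA$ and evaluate at $X\otimes t$. The right side becomes $-\xi(g)([A,X]\otimes ut)$. View $\xi(g)$ as a $k$-linear map $\m J\to\g^D$. By the uniqueness in Lemma~\ref{lem:lie},
\[
\xi(g)(ut)=-(g-1)a'(u,t)\quad\text{in }\g^D.
\]
Composing $a'$ with a linear section of the surjection $\gr^1\otimes_k(J/\m J)\to\m J$, we see that $\xi$ is a coboundary.
\end{proof}

\subsection{Trivializing relative cocycles}

\begin{prop}\label{prop:trivialize}
Let $\rho\colon G_T\to\GL_n(R_m)$ be a full lift, where $m\geq2$. Let $J$ be a finite $R$-module with $\m^2J=0$, and let $\m J\subset J_0\subset J$ be a submodule. Let $c$ be a relative cocycle with values in $\g(J_0)$ whose image in $H^2_c(G_T,\g(J))$ is orthogonal to all invisible classes. Then $c$ is trivialized by a cochain $b\in C^1(G_{T\cup Q},\g(J))$, for some finite set $Q$ disjoint from $T$, such that:
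\begin{enumerate}
\item every $w\in Q$ is adapted to $(\rho,E_w)$ for some root element $E_w$, and $b(\tau_w)=E_w\otimes t_w$ for some $t_w\in J$;
\item $b(\sigma_w)\in\g(J_0)$ for all $w\in Q$, and the $b(\tau_w)$ span $\g(J/J_0)$.
\end{enumerate}
Given $e\in\g(J)$ and $j\geq1$, we may also let $Q$ contain a nonempty set of \emph{exceptional} places, at which \textup{(1)} is replaced by the conditions $\rho(G_w)=1$, $q_w\equiv1\pmod{p^j}$ and $b(\tau_w)=e$.
\end{prop}

\begin{proof}
We may assume that $j\geq m$. Let $L$ be the field cut out by $\rho$ and $\mu_{p^j}$. Let $\mathcal A$ be the set of pairs $(\sigma,E\otimes t)$, where $t\in J$, the pair $(s,E)$ is admissible, $s\in U\times C$, and $\widehat\rho(\sigma)$ is the image of $s$.

Suppose that $\xi(\sigma)(E\otimes t)=0$ for all elements of $\mathcal A$. We may multiply $\sigma$ by any element of $\ker\widehat\rho$, and the elements $E\otimes t$ span $\g(J)$. Hence $\xi$ vanishes on $\ker\widehat\rho$, and so it comes from $\cG/N_m$. It is a homomorphism on $N_2\times C$, so it vanishes on $\Phi$. By \eqref{eq:U}, it is invisible. Thus Lemma~\ref{lem:inertia} applies, and gives $Q$ and $b$ satisfying (1).

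The reduction $x$ of $b$ is a cocycle with values in $M\coloneqq\g(J/J_0)$, and it is locally trivial at $T$. For $w\in Q$, let $y_w\colon G_w\to M$ be the homomorphism with $y_w(\sigma_w)=0$ and $y_w(\tau_w)=x(\tau_w)$. Let $K_2$ be the field cut out by $\mu_p$ and $\rho$ modulo $\m^2$. Apply Lemma~\ref{lem:frobenius} to $K_2\subset L$. For the generating family, take the images of pairs $(s_i,e_i)$, where $e_i=E_i\otimes t_i\in\g(J)$, the pair $(s_i,E_i)$ is admissible, and $s_i\in\Phi\cap(U\times C)$. Such a family exists by \eqref{eq:U}. If exceptional places are required, include the pair $(1,e)$ as well.

Since $G_{K_2}$ acts trivially on $\g(J)$, the classes $\Cor_{K_2/F}(\psi_i\otimes e_i)$ are defined in $H^1(F,\g(J))$. Adding cocycles which represent them to $b$, and adding the $w_i$ to $Q$, we obtain (1) and (2).
\end{proof}

\section{Proofs of Theorems~\ref{thm:finite} and \ref{thm:complete}}\label{sec:main}

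\subsection{Partial solutions}

Let $R'$ be a coefficient ring with $p\in\m^2$, and choose a surjection $W[[y_1,\dots,y_d]]\to R'$ which sends the $y_i$ to generators of $\m$. Its kernel contains $p-f$ for some $f\in(y_1,\dots,y_d)^2$. Thus $R'$ is a quotient of the regular ring $W[[y_1,\dots,y_d]]/(p-f)$, in which $p\in\m^2$ as well.

In this section, $R$ is the quotient of a regular coefficient ring of positive dimension, in which $p\in\m^2$, by the $N$th power of its maximal ideal. Here $4\leq N\leq\infty$, and $N=\infty$ means that $R$ itself is regular. There exist nonzero generators $a_1,\dots,a_r$ of $\m$ such that
\begin{equation}\label{eq:squares}
a_1^2+\dots+a_r^2\equiv p\pmod{\m^3}.
\end{equation}
Indeed, a product of two elements of $\m$ is a difference of two squares, we have $-a^2\equiv(p-1)a^2$, and we may append $p$ copies of any element of $\m$ to the list. We set $\zeta_i\coloneqq1+a_i$, and we work in one of the following two cases.
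\begin{enumerate}[label=(\Alph*)]
\item We have $\mu_p\not\subset F$.
\item Every $\zeta_i$ is a root of unity of $p$-power order.
\end{enumerate}
Condition (B) is automatic if $N<\infty$. It can also be arranged when $R$ is obtained from $W$ by adjoining a primitive $p$th root of unity $\zeta$: take all $\zeta_i$ equal to $\zeta$, with $r=2$ if $p=3$ and $r=p$ otherwise.

In case (B), let $w\nmid p$ be split in $K$, and suppose that the orders of all the $\zeta_i$ divide $q_w-1$. A \emph{toric lift} at $w$ is a conjugate, under $1+M_n(\m)$, of a lift of the form
\[
\sigma_w\longmapsto h(x),\qquad\tau_w\longmapsto h(\zeta_i^{\pm1}),\qquad x\in1+\m.
\]

Fix a set $T_0$ outside which $\bar\rho$ is unramified, and fix lifts to $W$ at the places of $T_0$, as in Proposition~\ref{prop:local}. A \emph{solution of level $m$} consists of a set $T\supset T_0$, a full lift $\rho\colon G_T\to\GL_n(R_m)$, and lifts $\rho_v\colon G_v\to\GL_n(R)$ of $\rho|_{G_v}$ for $v\in T$, such that:
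\begin{itemize}
\item for $v\in T_0$, the lift $\rho_v$ is conjugate to the fixed lift;
\item every other $\rho_v$ is a Steinberg lift or, in case (B), a toric lift;
\item in case (B), every $\zeta_i$ occurs in one of the toric lifts.
\end{itemize}
Its obstruction to lifting to $R_{m+1}$ is a class $o\in H^2_c(G_T,\g(\gr^m))$.

\subsection{The first-order deformation}

\begin{prop}\label{prop:first}
There exists a solution of level $2$ whose obstruction is orthogonal to all invisible classes in $H^1(G_T,\g(\gr^2)^D)$.
\end{prop}

\begin{proof}
For $l\geq0$, consider the rings
\[
B_l\coloneqq W[[u_1,\dots,u_l]]/(p^2,\ pu_i,\ u_iu_ju_{j'}),\qquad A_l\coloneqq B_l/(p,\ u_iu_j).
\]
The kernel of $B_l\to A_l$ is a $k$-vector space with basis $p$ and $u_iu_j$, for $i\leq j$. Set $\Xi\coloneqq H^1(\Gal(K/F),\g^D)$. For $\omega\in H^2_c(G_T,\g)$, we let $\bar\omega$ be its image in the Pontryagin dual $\Xi^\vee$, which is a $k$-vector space.

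\emph{Step 1: a sequence of cocycles.} We construct sets $T_0\subset T_1\subset\cdots$ and cocycles $x_l\in Z^1(G_{T_l},\g)$ such that
\[
r_l\coloneqq(1+u_1x_1+\dots+u_lx_l)\bar\rho\colon G_{T_l}\longrightarrow\GL_n(A_l)
\]
is full, together with local lifts $r_{l,v}$ of $r_l$ to $B_l$ for $v\in T_l$. The $r_{0,v}$ are the reductions of the fixed lifts. For $l\geq1$, we require the following.
\begin{enumerate}[label=(\roman*)]
\item For $v\in T_{l-1}$, the lift $r_{l,v}$ is conjugate to $r_{l-1,v}$ under $1+u_lM_n(B_l)$.
\item For $w\in T_l\setminus T_{l-1}$, the lift $r_{l,w}$ is a Steinberg lift which is unramified modulo $u_l$, except at a nonempty set of places in case (B). At those places, $q_w-1$ is divisible by $p^2$ and by the orders of the $\zeta_i$, and $r_{l,w}$ is given by $\sigma_w\mapsto1$, $\tau_w\mapsto h(1+u_l)$.
\end{enumerate}
Note that $(1+u_l)^p=1$ in $B_l$. Write the obstruction of $(r_l,(r_{l,v}))$ as
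\[
p\,\omega_0+\sum_{i\leq j\leq l}u_iu_j\,\omega_{ij},\qquad\omega_0,\omega_{ij}\in H^2_c(G_{T_l},\g).
\]
Setting $u_l=0$ and using Remark~\ref{rmk:enlarge}, we see that the pairing of $\omega_0$ or $\omega_{ij}$ with a given class is the same for all $l$ for which it is defined. Our last requirement is that
\begin{equation}\label{eq:prescribed}
\bar\omega_{il}=2\bar\omega_{ii}+\tfrac12\bar\omega_0\qquad(i<l).
\end{equation}

Suppose that the construction has been carried out up to $l-1$, so that the right side of \eqref{eq:prescribed} is known. We apply the results of Section~\ref{sec:invisible} to the ring $A_{l-1}$, the lift $r_{l-1}$, and the modules
\[
J\coloneqq A_{l-1},\qquad J_0\coloneqq\m J=\bigoplus_{i<l}ku_i.
\]
The classes in $\Xi^{l-1}\subset H^1(G_{T_{l-1}},\g(J_0)^D)$ vanish on $G_K$. By Lemma~\ref{lem:two-step}(2), this subgroup meets trivially the image of the invisible classes of $\g(J)^D$. By duality, there is a relative cocycle $c$ with values in $\g(J_0)$ which is orthogonal to that image, and whose $u_i$-component induces the right side of \eqref{eq:prescribed} on $\Xi$. Let $Q$ and $b$ be given by Proposition~\ref{prop:trivialize}. In case (B), we include exceptional places with
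\[
e=H\coloneqq\diag(1,-1,0,\dots,0).
\]
Set $T_l\coloneqq T_{l-1}\cup Q$, and let $x_l$ be the reduction of $b$ modulo $J_0$.

The $x_l(\tau_w)$, for $w\in Q$, span $\g$, and so $r_l$ is full. Since $x_l(\sigma_w)=0$, local lifts as in (ii) exist by Subsection~\ref{subsec:steinberg}. For $v\in T_{l-1}$, write $b|_{G_v}=c_v+dY_v$, and let $r_{l,v}$ be the conjugate of $r_{l-1,v}$ by $1-u_l\widetilde Y_v$, where $\widetilde Y_v$ lifts $Y_v$. This gives (i).

To check \eqref{eq:prescribed}, pass to the quotient $A_{l-1}[u_l]/(u_l^2)$ of $B_l$, and take $(1+u_lb)r_{l-1}$ as a set-theoretic lift of $r_l$. Its $2$-cocycle is $u_lc$, and its local cochain at $v\in T_{l-1}$ is $u_lc_v$. The places of $Q$ split in $K$, so by Remark~\ref{rmk:enlarge} they do not contribute to the pairing with $\Xi$. This proves \eqref{eq:prescribed}.

\emph{Step 2: specialization.} In the rest of this proof, we use the $k$-bilinear pairing whose composite with $\Tr$ is \eqref{eq:pairing}. Let $f$ range over the finite set $\Hom_{k[G_F]}(\g,\g^D)$. By Ramsey's theorem for triples, there is an infinite set of indices on which the quantities
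\begin{equation}\label{eq:colors}
\bar\omega_{ii},\qquad\langle\omega_0,fx_{j'}\rangle,\qquad\langle\omega_{ij},fx_{j'}\rangle
\end{equation}
depend only on $f$ and on the equalities and inequalities among $i,j,j'$. Let $\beta$ be the common value of $\bar\omega_{ii}$. Choose $4r$ indices in this set, and let $l$ be the largest. Define $B_l\to R_3$ by sending the corresponding variables, in increasing order, to
\[
\zeta_1-1,\ \zeta_1^{-1}-1,\ \zeta_1^{-1}-1,\ \zeta_1-1,\quad\ldots,\quad\zeta_r-1,\ \zeta_r^{-1}-1,\ \zeta_r^{-1}-1,\ \zeta_r-1,
\]
and the other variables to $0$. This is well defined because $p\in\m^2$, and it induces a surjection $A_l\to R_2$. Thus the image $\rho$ of $r_l$ is full. By (i) and (ii), the images of the $r_{l,v}$ are reductions of local lifts to $R$ of the required types. (At an exceptional place whose variable is sent to $0$, we use an unramified Steinberg lift.) We obtain a solution of level $2$ with obstruction
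\[
o=\omega_0\otimes p+\sum_{i\leq j}\omega_{ij}\otimes t_it_j\in H^2_c(G_{T_l},\g)\otimes_k\gr^2,
\]
where $t_i\in\gr^1$ is the image of $u_i$. From now on, all indices range over the $4r$ chosen ones. The $t_i$ form consecutive blocks $(a,-a,-a,a)$.

\emph{Step 3: orthogonality.} It suffices to show that $\langle o,\xi\rangle=0$ in $\gr^2$ for every invisible $\xi\in H^1(G_{T_l},\g^D)$. By Lemma~\ref{lem:invisible}, the restriction of $\xi$ to $G_K$ is the composite of $\sum_jx_j\otimes t_j$ with a $k$-linear equivariant map $\g\otimes\gr^1\to\g^D$. Hence $\xi$ is the sum of an element of $\Xi$ and of classes $\sum_j\phi(t_j)fx_j$, where $\phi\in\Hom_k(\gr^1,k)$.

By \eqref{eq:squares}, we have $\sum_it_i^2=4p$. Since $\sum_it_i=0$, we also have $\sum_{i<j}t_it_j=-2p$. Therefore \eqref{eq:prescribed} gives
\[
\bar o=\bigl(\bar\omega_0+4\beta-2(2\beta+\tfrac12\bar\omega_0)\bigr)\otimes p=0,
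\]
that is, $o$ is orthogonal to $\Xi$.

Now let $\xi=\sum_j\phi(t_j)fx_j$. Group the terms of $\langle o,\xi\rangle$ according to the relative order of their indices. By the property of \eqref{eq:colors}, the element $\langle o,\xi\rangle$ is a linear function of the five tensors
\begin{gather*}
\sum_it_i,\qquad\sum_it_i\otimes t_i\otimes t_i,\qquad\sum_{i<j<j'}t_i\otimes t_j\otimes t_{j'},\\
\sum_{i<j}t_i\otimes t_i\otimes t_j,\qquad\sum_{i<j}t_i\otimes t_j\otimes t_j.
\end{gather*}
Each of them vanishes for a single block $(a,-a,-a,a)$. The terms which involve several blocks also sum to zero, because one of these blocks contributes exactly one factor, and the sum of a block is zero. Hence $\langle o,\xi\rangle=0$.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Let $2\leq m\leq N-2$, and let $(T,\rho,(\rho_v))$ be a solution of level $m$. If $m=2$, suppose that it is as in Proposition~\ref{prop:first}. Then there is a solution of level $m+1$ which is congruent to $\rho$ modulo $\m^{\max(2,m-1)}$. At the places of $T$, its local lifts are conjugate to the $\rho_v$, up to a change of the parameter $x$ in the toric lifts. At every new place $w$, the local lift is a Steinberg lift with $\rho_w(\sigma_w)\in UN_m$.
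\end{prop}

\begin{proof}
Set $J_0\coloneqq\gr^m$. Let $J\coloneqq J_0$ if $m=2$, and $J\coloneqq\m^{m-1}/\m^{m+1}$ if $m\geq3$.

\emph{Step 1: we may assume that the image of $o$ in $H^2_c(G_T,\g(J))$ is orthogonal to all invisible classes.} For $m=2$, this is the hypothesis. Let $m\geq3$, let $\widetilde\xi$ be an invisible class of $\g(J)^D$, and let $\xi$ be its image in the cohomology of $\g(\gr^m)^D$. We claim that
\begin{equation}\label{eq:claim}
\lambda_\xi=0\quad\Longrightarrow\quad\langle o,\xi\rangle=0.
\end{equation}
In degrees at most $m+1$, the graded ring of $R$ agrees with a polynomial ring. By Lemma~\ref{lem:two-step}(1), the map $a_\xi$ therefore factors through the multiplication $\gr^1\otimes\gr^m\to\gr^{m+1}$. By Lemma~\ref{lem:invisible}, it defines an invariant element $a\in\g(\gr^{m+1})^D$. Extend it to an element $\widetilde a\in\g(\m^{m-1}/\m^{m+2})^D$, and consider the cocycle
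\[
\widetilde\eta\colon\cG\longrightarrow\g(J)^D,\qquad g\longmapsto\widetilde a-g\widetilde a.
\]
If $((g,z),E)$ is admissible, then $(g,z)$ multiplies both $E$ and $\mu_{p^\infty}$ by $z$, so $\widetilde\eta$ is invisible. Its image $\eta$ satisfies $\eta(1+uA)(X\otimes t)=a([A,X]\otimes ut)$, that is, $a_\eta=a_\xi$ and $\lambda_\eta=0$. If $\lambda_\xi=0$, Lemma~\ref{lem:two-step}(2) gives $\xi=\eta$. By construction, $\eta$ becomes trivial in the cohomology of $\g(\m^m/\m^{m+2})^D$. On the other hand, $o$ is the image of the obstruction to lifting $\rho$ to $R_{m+2}$, which lies in $H^2_c(G_T,\g(\m^m/\m^{m+2}))$. This proves \eqref{eq:claim}.

In case (A), we always have $\lambda_\xi=0$, and Step~1 is complete. In case (B), since the $a_i$ generate $\m$, it follows from \eqref{eq:claim} that there are $t_1,\dots,t_r\in\gr^m$ such that
\[
\langle o,\xi\rangle=\sum_i\Tr\lambda_\xi(a_i,t_i)\qquad\text{for all }\xi\text{ as above}.
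\]
Let $w$ be a toric place at which $\zeta_i$ occurs, and let $t\in\m^m$. Multiplying the parameter $x$ of $\rho_w$ by $1+t$ changes $o$ by the image under $\partial$ of the unramified class $\sigma_w\mapsto-H\otimes t$. This changes $\langle o,\xi\rangle$ by a fixed nonzero multiple of
\[
\xi(1+a_iH)(H\otimes t)=2\Tr\lambda_\xi(a_i,t).
\]
We may thus make $\langle o,\xi\rangle$ vanish for all $\xi$.

\emph{Step 2: construction of the lift.} Let $c$ be the relative cocycle attached to a set-theoretic lift $\widetilde\rho$ of $\rho$ to $R_{m+1}$, and let $Q$ and $b$ be given by Proposition~\ref{prop:trivialize}. As $J^2=0$ in $R_{m+1}$, the map $\rho'\coloneqq(1-b)\widetilde\rho$ is a homomorphism. It is congruent to $\rho$ modulo $J$, so it is full. At $v\in T$, it is conjugate to the reduction of $\rho_v$. For $w\in Q$, we have
\[
\rho'(\tau_w)=1-t_wE_w,\qquad\rho'(\sigma_w)\equiv\rho(\sigma_w)\pmod{\m^m}.
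\]
Since $w$ is adapted to $(\rho,E_w)$, there is a Steinberg lift $\rho_w$ whose reduction to $R_{m+1}$ is $(1+y_w)\rho'|_{G_w}$, for some unramified homomorphism $y_w\colon G_w\to\g(\gr^m)$.

Let $L$ be the field cut out by $\rho'$ and $\mu_{p^{m+1}}$. Since $\rho'$ is full, the largest abelian subextension of $L/K$ is cut out by $\mu_{p^{m+1}}$ and $\rho$ modulo $\m^2$. In particular, it is unramified outside $T$. We may therefore apply Lemma~\ref{lem:frobenius} to $K\subset L$, the module $\g(\gr^m)$, the class $x=0$ and the $y_w$. For the generating family, take pairs $(s_i,E_i\otimes t_i)$ with $(s_i,E_i)$ admissible and $s_i\in\Phi\cap(U\times C)$. Let $x'$ be a cocycle representing the resulting class.

The lift $(1+x')\rho'$ is conjugate to the reduction of $\rho_v$ at $v\in T$, and equal to the reduction of $\rho_w$ at $w\in Q$. At $w_i$, it sends $\tau_{w_i}$ to $1+t_iE_i$ and $\sigma_{w_i}$ to $\rho'(\sigma_{w_i})$. As $w_i$ is adapted to $(\rho',E_i)$, this is the reduction of a Steinberg lift. We have obtained the required solution.
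\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume that the given ring is not $k$. It is then a quotient of $R_{N-1}$, for some $R$ as above with $N<\infty$. We are in case (B), and Propositions~\ref{prop:first} and~\ref{prop:step} give a solution of level $N-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
We may assume that $R$ is regular of positive dimension. We are in case (A). Propositions~\ref{prop:first} and~\ref{prop:step} give lifts $\rho_m$ to $R_m$ for all $m\geq2$, with $\rho_{m+1}\equiv\rho_m\pmod{\m^{m-1}}$. Their limit is a continuous lift to $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classification}]
If $p\in\m^2$, apply Theorem~\ref{thm:finite} or Theorem~\ref{thm:complete}. Otherwise, the quotient of $R_2$ by a hyperplane of $\gr^1$ not containing $p$ is $W_2(k)$. By \cite[Theorem~1.3]{Sca26}, some representation of $G_F$ over $\F_p$ has a nonzero obstruction to lifting to $\Z/p^2\Z$. This class remains nonzero after extension of scalars to $k$, and so $G_F$ is not $R$-liftable.
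\end{proof}

\section{Proof of Theorem~\ref{thm:dvr}}\label{sec:dvr}

Let $\pi$ be a uniformizer of $\cO$, let $\ell(-)$ denote length over $\cO$, and set $D\coloneqq n^2-1$. The results of Section~\ref{sec:main} apply to $R=\cO$, in case (B) under assumption (1) and in case (A) under assumption (2).

\subsection{Uniform local families}

If $z\neq1$, the matrices with distinct eigenvalues are dense among the $g\in N_1$ such that $gEg^{-1}=zE$. All root elements are conjugate, and $\Phi$ is open in $N_1\times C$. Hence, for $a$ large enough, the set
\[
U\coloneqq\{g\in N_1:\operatorname{disc}(g)\not\equiv0\pmod{\pi^a}\}
\]
satisfies \eqref{eq:U}, where $\operatorname{disc}(g)$ is the discriminant of the characteristic polynomial.

We construct solutions of all levels using this set $U$. Whenever a Steinberg lift is introduced, it is only prescribed modulo a power of $\pi$, and we choose it so that Frobenius has distinct eigenvalues. Only finitely many places are introduced before level $a$. After increasing $a$, we may therefore assume that all the Steinberg lifts, at all levels, satisfy
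\begin{equation}\label{eq:disc}
\operatorname{disc}(\rho_w(\sigma_w))\not\equiv0\pmod{\pi^a}.
\end{equation}
We also fix an admissible pair $((g_0,z_0),e_{12})$ with $g_0$ diagonal and, increasing $a$ again, $\operatorname{disc}(g_0)\not\equiv0\pmod{\pi^a}$.

\begin{lemma}\label{lem:charts}
There is an integer $j_1\geq1$ with the following property. Let $\rho_v$ be a local lift occurring in one of our solutions, or any Steinberg lift satisfying \eqref{eq:disc}. Then there exist a saturated submodule $Z_v\subset Z^1(G_v,\mathfrak{sl}_n(\cO))$ containing the coboundaries, where $G_v$ acts through $\rho_v$, and lifts $\rho_v[z]$ to $\cO$ for $z\in\pi^{j_1}Z_v$, such that $\rho_v[0]=\rho_v$ and
\begin{equation}\label{eq:chart}
\rho_v[z+\pi^jy]\equiv(1+\pi^jy)\rho_v[z]\pmod{\pi^{j+i-j_1}}
\end{equation}
for all $j\geq i\geq j_1$, $z\in\pi^iZ_v$ and $y\in Z_v$. The rank of $Z_v$ is $(1+[F_v:\Q_p])D$ if $v\mid p$, and $D$ at the other finite places.
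\end{lemma}

\begin{proof}
The lifts at $v$ factor through a topologically finitely generated quotient of $G_v$, so they form a closed subset of a power of $\GL_n(\cO)$. We exhibit an analytic manifold of lifts through $\rho_v$, over the field $\cO[1/p]$, which is stable under conjugation near the identity. We let $Z_v$ be the module of integral cocycles in its tangent space. The implicit function theorem then gives \eqref{eq:chart}, and the constant $j_1$ can be chosen uniformly on compact families of such pointed manifolds.

If $v$ is archimedean, we take the conjugacy class of $\rho_v$. Suppose that $v$ is a finite place of $T_0$ or a toric place. There are finitely many such places. At each of them, $\rho_v$ stays in a compact set of lifts which satisfy $\Hom_{G_v}(\rho_v,\rho_v(1))=0$. This follows from Proposition~\ref{prop:local} for $v\in T_0$. For a toric lift, it holds because Frobenius is scalar on each eigenspace of inertia. By local duality, $H^2(G_v,\mathfrak{sl}_n(\cO[1/p]))=0$. Hence the space of all lifts is smooth at $\rho_v$, and Tate's Euler characteristic formula gives its dimension.

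For the Steinberg lifts, consider the triples $(g,\Lambda,X)$, where $g\in N_1$ satisfies $\operatorname{disc}(g)\not\equiv0\pmod{\pi^a}$, the line $\Lambda=\cO E$ is spanned by a root element and normalized by $g$, and $X\in\pi\Lambda$. The line $\Lambda$ is determined by an ordered pair of eigenvalues of $g$, and these are simple. Hence the triples form a compact manifold of dimension $D+1$, on which $(g,\Lambda,X)\mapsto(g,1+X)$ is an immersion and the ratio of the two eigenvalues is a submersion. We take the fiber of this submersion over $q_w$.
\end{proof}

If $\rho_w$ is an unramified Steinberg lift with $E=e_{12}$ and $\rho_w(\sigma_w)$ diagonal, this construction gives
\begin{equation}\label{eq:Zw}
Z_w=\{z:z(\tau_w)\in\cO e_{12},\ \alpha(z(\sigma_w))=0\},\qquad\alpha(X)\coloneqq X_{11}-X_{22},
\end{equation}
where the values $z(\tau_w)$ and $z(\sigma_w)$ are otherwise arbitrary.

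\subsection{Selmer groups}

Set $V_j\coloneqq\mathfrak{sl}_n(\cO/\pi^j)$. The Lie algebra of $\cG$ is $\mathfrak{sl}_n(\cO[1/p])\oplus\Q_p$. By Lazard's comparison theorem \cite[V.2.4.10]{Laz65} and Whitehead's vanishing theorem, $\mathfrak{sl}_n(\cO[1/p])$ and its Tate dual have no cohomology over $\cG$. They are also absolutely irreducible over $N_1$. Hence there is an integer $\kappa\geq1$ such that, for all $j$:
\begin{enumerate}[label=(\alph*)]
\item the groups $H^0$ and $H^1$ of $\cG$ with values in $V_j$ or $V_j^D$ have length at most $\kappa$;
\item an $N_1$-stable submodule of $V_j$ or $V_j^D$ which is not killed by $\pi^{i+\kappa}$ contains all the $\pi^{i+1}$-torsion.
\end{enumerate}
Set $d\coloneqq3\kappa+1$, and fix one of our solutions $(T,\rho,(\rho_v))$, of level $m\geq4d+j_1+a$. For $j\leq2d$, define
\begin{align*}
\cZ_j&\coloneqq\{\phi\in Z^1(G_T,V_j):\phi|_{G_v}\in Z_v/\pi^j\text{ for all }v\in T\},\\
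\cZ_j^*&\coloneqq\{\xi\in Z^1(G_T,V_j^D):\xi_v\text{ is orthogonal to }Z_v/\pi^j\text{ for all }v\in T\}.
\end{align*}
Write $\cZ$ and $\cZ^*$ for these modules when $j=2d$, and $\Sel$ and $\Sel^*$ for their quotients by the coboundaries. We have $\cZ_j^*=\cZ^*[\pi^j]$ and, as the $Z_v$ are saturated, $\cZ_j\simeq\cZ[\pi^j]$. In terms of cocycles, the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW08} reads
\[
\ell(\cZ_j)-\ell(\cZ_j^*)=j\sum_{v\in T}(\operatorname{rank}Z_v-D).
\]
The sum is nonnegative, because a number field $F$ has at most $[F:\Q]$ archimedean places. Subtracting the formulas for $2d$ and for $j$, we get
\begin{equation}\label{eq:lengths}
\ell(\pi^j\cZ^*)\leq\ell(\pi^j\cZ).
\end{equation}

\begin{lemma}\label{lem:selmer}
After adding to $T$ finitely many places, equipped with unramified Steinberg lifts of $\rho$ satisfying \eqref{eq:disc}, we have $\pi^{2d-1}\Sel^*=0$.
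\end{lemma}

\begin{proof}
Suppose that $\pi^{2d-1}\Sel^*\neq0$. We show that one can decrease $\ell(\cZ)$ by adding one such place; this can only happen finitely many times. Set $i\coloneqq d+2\kappa$, so that $i+\kappa=2d-1$.

We first show that $\pi^i\Sel\neq0$. Otherwise $\pi^i\cZ$ consists of coboundaries. It is then generated by $D$ elements and killed by $\pi^{2d-i}$, and \eqref{eq:lengths} gives $\ell(\pi^i\cZ^*)\leq(2d-i)D$. By (a), the multiples by $\pi^i$ of the coboundaries in $\cZ^*$ form a submodule of length at least $(2d-i)D-\kappa$. Thus $\pi^{i+\kappa}\Sel^*=0$, a contradiction.

Choose $\phi\in\cZ$ and $\xi\in\cZ^*$ whose classes are not killed by $\pi^i$. By (a) and inflation--restriction, their restrictions to $\ker\widehat\rho$ are homomorphisms not killed by $\pi^{d+\kappa}$. By (b), neither of the homomorphisms
\[
\sigma\longmapsto\pi^d\alpha(\phi(\sigma)),\qquad\sigma\longmapsto\pi^d\xi(\sigma)|_{\cO e_{12}}
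\]
vanishes on $\ker\widehat\rho$. On the coset $\widehat\rho^{-1}(g_0,z_0)$, the zero set of each of these two functions is therefore empty or a coset of a subgroup of index at least $p\geq3$ in $\ker\widehat\rho$. So there is an element of this coset at which neither function vanishes. By Chebotarev's theorem, there is a place $w\notin T$, split in $K$, such that $\rho(\sigma_w)\equiv g_0\pmod{\pi^m}$, $q_w\equiv z_0\pmod{p^m}$, and neither function vanishes at $\sigma_w$. Equip $w$ with an unramified diagonal Steinberg lift of $\rho|_{G_w}$, and let $\cZ'$ be the analogue of $\cZ$ for $T\cup\{w\}$.

By \eqref{eq:Zw}, the intersection $\cZ\cap\cZ'$ is the kernel of $\phi'\mapsto\alpha(\phi'(\sigma_w))$ on $\cZ$, so it has colength greater than $d$ in $\cZ$. It is also the kernel of $\phi'\mapsto\phi'(\tau_w)$ on $\cZ'$. Brauer reciprocity for $\phi'\cup\xi$ shows that $\xi(\sigma_w)$ kills $\phi'(\tau_w)$ for all $\phi'\in\cZ'$. These values thus form a submodule of $(\cO/\pi^{2d})e_{12}$ of length less than $d$. Hence $\ell(\cZ')<\ell(\cZ)$.
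\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dvr}]
Let $T$ be as in Lemma~\ref{lem:selmer}. For every $j\geq m$, we construct a lift $\rho_j\colon G_T\to\GL_n(\cO/\pi^j)$ whose restriction to each $G_v$, for $v\in T$, is the reduction of $\rho_v[z_v]$ for some $z_v\in\pi^{m+1-2d}Z_v$. We start with $\rho_m=\rho$, and we require that
\[
\rho_{j+1}\equiv\rho_j\pmod{\pi^{j+1-2d}}.
\]
In particular, the action of $G_T$ on $V_{2d}$ does not depend on $j$.

Suppose that $\rho_j$ is given. Let $o\in H^2_c(G_T,V_{2d})$ be the obstruction to lifting it modulo $\pi^{j+2d}$, with local lifts $\rho_v[z_v]$. Using the same set-theoretic lift, we see that the obstruction to lifting $\rho_j\bmod\pi^{j+1-2d}$ to $\cO/\pi^{j+1}$ is $\pi^{2d-1}o$. By Lemma~\ref{lem:selmer}, this class is orthogonal to $\Sel^*$. By duality, it equals $\partial((y_v))$ for some $y_v\in Z_v$. As $Z_v$ contains the coboundaries, we may choose the $y_v$ so that there is a lift $\rho_{j+1}\colon G_T\to\GL_n(\cO/\pi^{j+1})$ of $\rho_j\bmod\pi^{j+1-2d}$ with
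\[
\rho_{j+1}|_{G_v}\equiv(1+\pi^{j+1-2d}y_v)\rho_v[z_v]\equiv\rho_v[z_v+\pi^{j+1-2d}y_v]\pmod{\pi^{j+1}}.
\]
The second congruence follows from \eqref{eq:chart}, since $m\geq4d+j_1$. This completes the induction. The limit of the $\rho_j$ is a lift of $\bar\rho$ to $\GL_n(\cO)$ which is unramified outside $T$. It is full modulo $\pi^2$, so its image contains $N_1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:semisimple}}

In this section the determinant is not fixed. Obstructions are defined as in Section~\ref{sec:prelim}, with $\mathfrak{gl}_n$ in place of $\mathfrak{sl}_n$.

\begin{proof}[Proof of Theorem~\ref{thm:semisimple}]
The second assertion follows from the first, because the vanishing of the obstruction to lifting to $W_2$ can be checked after extension of scalars.

For the first assertion, we argue by induction on $n$, for all $F$ at once. We may assume that $\bar\rho$ is irreducible and not induced from a proper open subgroup. Set $G'\coloneqq G_{F(\mu_{p^\infty})}$. Since $G_F/G'$ is procyclic, Clifford theory shows that $\bar\rho|_{G'}$ is irreducible. Let $k$ be a finite field over which $\bar\rho$ is defined, let $\zeta$ generate $\mu_{p^\infty}(F)$, and fix $m$. By induction on $j\leq m$, we construct a set $T$, a lift $\rho\colon G_T\to\GL_n(W/p^j)$, and local lifts $\rho_v$ of $\rho$ to $W/p^m$ for $v\in T$, such that
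\begin{equation}\label{eq:det}
\det\rho_v=\delta\quad\text{or}\quad\zeta\in F_v^{\times p^m}\qquad\text{for every }v\in T.
\end{equation}
For $j=1$, we use Proposition~\ref{prop:local}.

Let $j<m$, set $M\coloneqq\mathfrak{gl}_n(k)$, and let $o\in H^2_c(G_T,M)$ be the obstruction to lifting modulo $p^{j+1}$. We wish to apply Lemma~\ref{lem:inertia} to
\[
\mathcal A\coloneqq\{(\sigma,t\bar\rho(\sigma)):\sigma\in G',\ t\in k\}.
\]
Let $\xi\in H^1(G_T,M^D)$ be killed by $\mathcal A$. Identifying $M^D$ with $M$ over $G'$, this means that the deformation $(1+\varepsilon\xi)\bar\rho$ of $\bar\rho|_{G'}$ to the dual numbers has the same trace as the trivial deformation. By Carayol's theorem \cite[Th\'eor\`eme~1]{Car94}, it is trivial. Thus $\xi|_{G'}=0$. By inflation--restriction and Schur's lemma, $\xi$ is the image of a class $\xi_0\in H^1(G_F/G',k^D)$ under the dual of $\tr\colon M\to k$. Such a class is the tensor product of a functional $k\to\F_p$ and the Kummer class of $\zeta$; it is zero if $\mu_p\not\subset F$.

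Identify $k$ with the subgroup $(1+p^jW)/(1+p^{j+1}W)$ of $P\coloneqq(1+pW)/(1+p^{j+1}W)$. Then $\xi_0$ lifts to a class $\xi_1\in H^1(G_T,P^D)$, which is the tensor product of a homomorphism $P\to\Z/p^j\Z$ and the Kummer class of $\zeta$ modulo $p^j$. The cochain $\det(\widetilde\rho)\delta^{-1}$ shows that the image of $\tr(o)$ in $H^2_c(G_T,P)$ is $-\partial((\det(\rho_v)\delta^{-1})_v)$. By \eqref{eq:det}, this is orthogonal to $\xi_1$. Hence $\langle o,\xi\rangle=\langle\tr(o),\xi_0\rangle=0$.

Lemma~\ref{lem:inertia} now gives a lift $\rho'$ modulo $p^{j+1}$, which at $v\in T$ is conjugate to the reduction of $\rho_v$. We may arrange that every new place $w$ splits in $F(\mu_{p^m},\zeta^{1/p^m})$, and we have
\[
\rho'(\tau_w)=1+p^jt_w\rho'(\sigma_w)\qquad\text{for some }t_w\in W.
\]
Choose any lift $g\in\GL_n(W/p^m)$ of $\rho'(\sigma_w)$. The matrix $1+p^jt_wg$ commutes with $g$, and its order divides $p^m$, hence $q_w-1$. Thus $\sigma_w\mapsto g$, $\tau_w\mapsto1+p^jt_wg$ defines a lift of $\rho'|_{G_w}$ to $W/p^m$, and \eqref{eq:det} holds at $w$. This completes the induction.
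\end{proof}

\end{document}
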